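\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{aprop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gS}{\mathfrak S}
\newcommand{\rbar}{\bar r}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Hom}{Hom}
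\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Equations for the support of the Breuil--M\'ezard cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q_p$ be a finite extension of ramification index $e$, and let
$p\ge 7en^2$. We show that the reduced Emerton--Gee stack of rank $n$ is,
Zariski locally at every point, the reduced stack of solutions of one explicit
matrix differential equation. No genericity or semisimplicity is assumed. For
larger $p$ the same equation describes the infinitesimal neighbourhoods of the
reduced stack in characteristic $p$. This gives equations for the space
carrying the Breuil--M\'ezard cycles of an arbitrary $n$-dimensional mod $p$
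representation of $G_K$. Along the way we show that every such representation
has, up to twist, a regular semistable lift in the Fontaine--Laffaille range.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the space on which the Breuil--M\'ezard cycles live. Let
$K/\Q_p$ be finite, and let $\rbar:G_K\to\GL_n(\F)$ be a continuous
representation over a finite field of characteristic $p$. The geometric
Breuil--M\'ezard conjecture of Emerton and Gee \cite{EG14} expresses the special
fibre of each potentially crystalline lifting ring of $\rbar$ as a linear
combination of cycles $\mathcal C_a$ indexed by Serre weights. They later showed
\cite{EG23} that all these special fibres, for all $\rbar$, are supported on a
single algebraic stack $\cX_{n,\red}$, the reduced moduli stack of \'etale
$(\varphi,\Gamma)$-modules.

The components of $\cX_{n,\red}$ are constructed as closures of families of
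triangular representations, and this construction gives no equations for them.
Explicit charts are known in rank two and along generic components (see
Remark~\ref{rem:earlier}). We give explicit charts for the whole stack, in every
rank and for every $K$, once $p$ is large compared with $n$ and the ramification
index. For $K=\Q_p$ the equation is
\[
u\Bigl(A\Theta-u\frac{dA}{du}\Bigr)A^{-1}\equiv\Theta\pmod u,
\]
where $A$ is a matrix of power series and $\Theta$ is a constant matrix.

This equation is a matrix form of Breuil's modules with monodromy \cite{Br98},
which were designed for semistable representations of small weight. The point
of the paper is that, for large $p$, they account for all mod $p$
representations of dimension $n$, and for all their algebraic families.

Section~\ref{sec:background} contains background material. In
Section~\ref{sec:breuil} we attach $(\varphi,\Gamma)$-modules to families of
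solutions of the equation. In Section~\ref{sec:ext} we prove that the resulting
Galois representations are closed under \emph{all} extensions, provided that
their weights stay away from the ends of the permitted range.
Section~\ref{sec:main} contains the proofs of the main results. The one global
argument that we need is in an appendix.

\subsection{Summary of results}
Let $k$ be the residue field of $K$, let $q=\#k$, and let $e$ be the
ramification index. Fix a uniformiser $\pi$ with Eisenstein polynomial
$P(u)\in W(k)[u]$, and let $c\in k^\times$ be the $p$th power of the reduction
of $P(0)/p$. Put $h=p-2$ and $\partial=u\,d/du$. For an $\F_p$-algebra $R$, let
$\gS_R=(k\otimes_{\F_p}R)[[u]]$, with the $R$-linear endomorphism $\varphi$
given by the $p$th power on $k$ and on $u$.

\begin{df}\label{df:Y}
Consider pairs $(A,\Theta)$ with $A\in\GL_n(\gS_R[1/u])$ and
$\Theta\in M_n(k\otimes R)$, such that $A$ and $u^hA^{-1}$ have no pole, and
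\begin{equation}\label{eq:main}
\Psi:=u^e(A\Theta-\partial A)A^{-1}\ \text{ has no pole, and }\
\varphi(\Psi(0))=c\,\Theta .
\end{equation}
Let $Y_n$ be the scheme of such pairs, with $A$ taken modulo left
multiplication by $1+uM_n(\gS_R)$. It is of finite type over $\F_p$. Put
\[
\cB_n=[Y_n/\Res_{k/\F_p}\GL_n],\qquad
(A,\Theta)\cdot B=\bigl(B^{-1}A\varphi(B),\ \varphi(B)^{-1}\Theta\varphi(B)\bigr).
\]
\end{df}

Over a field containing $k$, a point of $Y_n$ is a tuple of $[k:\F_p]$ pairs of
matrices, and $\varphi$ enters the definition only as a cyclic shift of the
tuple. So the shape of the equations does not depend on $p$.

Fix a finite field $\F\supset k$. We regard $\cB_n$ as a stack over $\F$, and
write $\cX_n$ for the fibre over $\F$ of the Emerton--Gee stack. For a stack
$\cY$, let $\cY^{(m)}$ be the closed substack cut out by the $m$th power of the
ideal of $\cY_\red$. Thus $\cY^{(1)}=\cY_\red$.

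\begin{thm}\label{thm:main}
Let $n\ge2$ and $m\ge1$, and suppose that $p\ge(2m+5)en^2$. There are a morphism
$T:\cB_n\to\cX_n$ and an open substack $\cU\subset\cX_n$ with the following
properties.
\begin{enumerate}
\item $T$ induces an isomorphism $T^{-1}(\cU)^{(m)}\cong\cU^{(m)}$.
\item The twists of $\cU$ by the characters of $\Gal(K(\pi^{1/(q-1)})/K)$ cover
$\cX_n$.
\end{enumerate}
In particular, if $p\ge7en^2$, then every point of $\cX_{n,\red}$ has an open
neighbourhood isomorphic to an open substack of $\cB_{n,\red}$.
\end{thm}

The proof begins with the following statement about individual
representations.

\begin{thm}\label{thm:lifts}
Let $n\ge2$ and $p\ge4n(en+1)$. Every continuous
$\rbar:G_K\to\GL_n(\overline\F_p)$ has a twist by a character which admits a
semistable lift with regular Hodge--Tate weights in $[0,(p-2)/e]$.
\end{thm}

Here is what Theorem~\ref{thm:main} says about the cycles of \cite{EG14}. Let
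$R^\square_{\rbar}$ be the universal lifting ring and $\varpi$ a uniformiser of
its coefficient ring.

\begin{cor}\label{cor:cycles}
Let $n\ge2$ and $p\ge7en^2$, and let $\rbar$ be any continuous $n$-dimensional
representation over $\F$. There is a quotient $R^\Br_{\rbar}$ of
$R^\square_{\rbar}/\varpi$ with the following properties.
\begin{enumerate}
\item $R^\Br_{\rbar}$ and a completed local ring of $Y_{n,\F}$ become
isomorphic after adjoining formal variables to each.
\item The support of the special fibre of any potentially semistable or
potentially crystalline lifting ring of $\rbar$, of any regular weight and any
inertial type, is a union of irreducible components of $\Spec R^\Br_{\rbar}$.
Every component occurs in this way.
\end{enumerate}
In particular the cycles $\mathcal C_a$ of \cite[\S5.5]{EG14} are linear
combinations of the irreducible components of $\Spec R^\Br_{\rbar}$.
\end{cor}

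The equations take a very short form at the unramified representations of
$G_{\Q_p}$, which are as far as possible from being generic. For $g\in\GL_n$
and $\Theta\in M_n$ with $\Theta^n=0$, define
\[
Q_0=1,\qquad Q_i=(i-\ad\Theta)^{-1}\bigl(g^{-1}\Theta g\,Q_{i-1}\bigr)
\quad(1\le i\le n).
\]
Let $Z_n$ be the $\Z[1/n!]$-scheme of pairs $(g,\Theta)$ with $\Theta^n=0$ and
$Q_n=0$. The group $\GL_n$ acts on it by conjugation.

\begin{cor}\label{cor:unram}
Let $K=\Q_p$, $n\ge2$ and $p\ge7n^2$. An open substack of $\cX_{n,\red}$
containing all unramified representations is isomorphic to an open substack of
$[(Z_{n,\F})_\red/\GL_n]$ containing the locus $\Theta=0$.
\end{cor}

\begin{remark}
For $n=2$ the reduced scheme is $\tr\Theta=\det\Theta=\tr(g\Theta)=0$. Its
multiplicity at $(g,0)$ is $4$ if $g$ is scalar and $2$ otherwise. These agree
with the known multiplicities of the crystalline lifting rings of weights
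$(0,p-1)$ at unramified representations \cite{Ki09,Sa14}. They belong to the
cases of Serre weight $\mathrm{Sym}^{p-2}$ discussed in the introduction of
\cite{EG14}.
\end{remark}

\begin{remark}\label{rem:earlier}
In rank two, the components of $\cX_{n,\red}$ are described through potentially
Barsotti--Tate representations in \cite{CEGS}, with explicit non-generic charts
in \cite{LHMM}. In higher rank, for unramified $K$, Le, Le Hung, Levin and Morra
\cite{LLHLM} describe the components labelled by sufficiently generic Serre
weights by a monodromy condition on an affine flag variety. In that setting the
residue of the connection is fixed by a tame type. In \eqref{eq:main} it is the
unknown $\Theta$.

Bartlett, Le Hung and Levin \cite{BLHL} embed the special fibres of resolutions
of certain crystalline stacks into a stack defined by a crystalline analogue of
\eqref{eq:main}, with no bound on $e$. Emerton, Gee, Pan and Zhu
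\cite[\S3.1]{EGPZ} observe that tamely potentially semistable stacks of a fixed
regular weight cover $\cX_{n,\red}$. These results concern closed substacks and
their resolutions. Theorem~\ref{thm:main} gives isomorphisms on \emph{open}
substacks, so it describes all the components through a point together.
\end{remark}

\begin{remark}
We do not determine the multiplicities of the components in the cycles
$\mathcal C_a$, and we do not prove the Breuil--M\'ezard conjecture. The
constants above are not optimised. Some restriction on $n$ in terms of $p$ is
needed in Theorem~\ref{thm:lifts}, by the ramification bounds of \cite{CL11}.
\end{remark}

\subsection{Acknowledgments}
Over a finite field, the objects of Section~\ref{sec:breuil} and their basic
properties are essentially due to Breuil \cite{Br98} and Caruso \cite{Ca06}. We
reprove what we need in a form that works in families. Lemma~\ref{lem:stack}
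uses an argument of Pappas and Rapoport \cite{PR09}, and Lemma~\ref{lem:fuchs} is
the bound of G\'erard and Levelt \cite{GL73}. The change of weight in the
appendix is the method of Ash and Stevens \cite{AS86}.

\subsection{Notation and conventions}
Throughout, $p$ is odd and $e\le h=p-2$. We take coefficients in a sufficiently
large finite extension of $\Q_p$, with ring of integers $\cO$, uniformiser
$\varpi$ and residue field $\F$. The cyclotomic character has Hodge--Tate weight
$-1$, and $\omega$ is its reduction. As in \cite[\S4.1]{EG14}, a tuple
$\lambda=(\lambda_\kappa)_{\kappa:K\hookrightarrow\overline\Q_p}$ of dominant
weights gives an algebraic $\cO$-representation $L_\lambda$ of $\GL_n(\cO_K)$,
and \emph{Hodge type} $\lambda$ means that the $\kappa$-Hodge--Tate weights are
$\lambda_{\kappa,i}+n-i$.

Choose compatible $p$-power roots of $\pi$, generating a field $K_\infty$. We
identify $u$ with the corresponding element of the ring of integers $\cO^\flat$
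of the tilt $C^\flat$ of $\widehat{\overline K}$, and normalise the valuation by
$v(u)=1$. For an $\F_p$-algebra $R$, let $\cO^\flat_R$ be the $u$-adic
completion of $\cO^\flat\otimes_{\F_p}R$. Its $R$-linear Frobenius $\varphi$ is
bijective.

\section{Background on stacks and Kisin modules}\label{sec:background}

\subsection{The Emerton--Gee stack}\label{ss:EG}
We use the following facts from \cite{EG23} (see Theorem~1.2.1, Propositions
2.7.8 and 3.6.3, and \S4.8 there).

\begin{enumerate}
\item $\cX_n$ is a Noetherian formal algebraic stack, and $\cX_{n,\red}$ is
algebraic of finite type.
\item For $R$ of finite type, $\cX_n(R)$ is the groupoid of projective \'etale
$\varphi$-modules of rank $n$ over $\cO^\flat_R[1/u]$ with a commuting
continuous semilinear action of $G_K$. For $R$ finite, taking
$\varphi$-invariants identifies it with the groupoid of rank $n$ representations
of $G_K$ over $R$. The ring $R^\square_{\rbar}/\varpi$ is versal at $\rbar$.
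\item For each Hodge type $\lambda$ and inertial type $\tau$ there is a closed
algebraic substack $\cX_n^{\lambda,\tau}\subset\cX_n$ whose pullback to
$R^\square_{\rbar}/\varpi$ is $R^{\st,\lambda,\tau}_{\rbar}/\varpi$. Here
$R^{\st,\lambda,\tau}_{\rbar}$ is Kisin's $\cO$-flat potentially semistable
lifting ring. If it is non-zero, its special fibre is equidimensional of
dimension $n^2+[K:\Q_p]n(n-1)/2$. The same holds in the potentially crystalline
case.
\end{enumerate}

Thus $\rbar$ is a point of $\cX^{\lambda,\tau}_n$ exactly when it has a
potentially semistable lift of type $(\lambda,\tau)$. Let
$I_{\rbar}\subset R^\square_{\rbar}/\varpi$ be the ideal defined by
$\cX_{n,\red}$. It is radical, because versal rings of a reduced stack of finite
type are reduced.

\begin{lem}\label{lem:iso}
A morphism of finite type algebraic stacks over $\F$ which is an equivalence on
$R$-points for every finite local $\F$-algebra $R$ is an isomorphism.
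\end{lem}
\begin{proof}
A representable morphism with this property is \'etale by the infinitesimal
criterion, and its fibres over $\overline\F$-points are single points. So it is
an isomorphism. The property is inherited by the diagonal, which is
representable. Hence the morphism is a monomorphism, and so is representable.
\end{proof}

\subsection{Kisin modules of small height}
A \emph{Kisin module} over $R$ will mean a finite projective $\gS_R$-module
$\gM$ of constant rank, with an injection $\varphi^*\gM\to\gM$ whose cokernel is
killed by $u^h$. We write $\gM_0$ for its image, so that
$\gM_0\subset\gM\subset u^{-h}\gM_0$. Locally on $\Spec R$ there is a basis
$\beta$, and we write $\varphi(\beta)=\beta A$. Then $\beta A$ is a basis of
$\gM_0$.

\begin{lem}\label{lem:contract}
Let $A$, $A'$ be invertible matrices over $\cO^\flat_R[1/u]$ such that $A$,
$A'$, $u^hA^{-1}$ and $u^hA'^{-1}$ are integral, and suppose that
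$bA=A'\varphi(b)$.
\begin{enumerate}
\item If $b\equiv0\pmod u$, then $b=0$.
\item If $b$ has entries in $\gS_R[1/u]$, then it has entries in $\gS_R$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $v(b)\ge pv(b)-h$ and $pv(b)\ge v(b)-h$. So if $b\ne0$, then
$|v(b)|\le h/(p-1)<1$.
\end{proof}

\section{Breuil modules in families}\label{sec:breuil}

\subsection{The stack $\cB_n$}
Let $\gM$ be a Kisin module and $\Theta$ an endomorphism of $\gM_0/u\gM_0$.
Given a basis $\beta$, we regard $\Theta$ as a constant matrix in the basis
$\beta A$, and let $\nabla=\partial+\Theta$ act on $\gM[1/u]$ in these
coordinates. The operator $\nabla$ preserves each $u^i\gM_0$, and the matrix of
$u^e\nabla$ in the basis $\beta$ is the matrix $\Psi$ of \eqref{eq:main}.

Replacing $\beta$ by $\beta B$ replaces $\beta A$ by $\beta A\varphi(B)$. Since
$\varphi(B)$ is a power series in $u^p$, this changes $\nabla$ by a linear map
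sending $\gM_0$ into $u^p\gM_0$, and hence $u^{-h}\gM_0$ into $u^2\gM_0$.
Therefore condition \eqref{eq:main} is independent of $\beta$. So is the
$\nabla$-stability of any lattice between $\gM_0$ and $u^{-h}\gM_0$.

\begin{df}
A \emph{Breuil module} over $R$ is a pair $M=(\gM,\Theta)$ satisfying
\eqref{eq:main}. Morphisms are the morphisms of Kisin modules commuting with
$\Theta$. We say that $M$ has \emph{margin} $a$ if
$u^{-a}\gM_0\subset\gM\subset u^{a-h}\gM_0$.
\end{df}

The operator $u^e\nabla$ sends $u^i\gM_0$ into $u^{i+e}\gM_0$, so it is
topologically nilpotent. Hence $\Psi(0)$ and $\Theta$ are always nilpotent.

\begin{lem}\label{lem:stack}
The stack of Breuil modules of rank $n$ is $\cB_n$.
\end{lem}
\begin{proof}
Let $\mathcal K=1+uM_n(\gS_R)$. A change of basis by $B\in\mathcal K$ fixes
$\Theta$ and multiplies $A$ on the left by $B^{-1}A\varphi(B)A^{-1}$. The
endomorphism $B\mapsto A\varphi(B)A^{-1}$ of $\mathcal K$ is contracting, since
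$pi-h>i$ for $i\ge1$. So $B\mapsto B^{-1}A\varphi(B)A^{-1}$ is a bijection of
$\mathcal K$. Thus $\mathcal K$ acts freely, with orbits the cosets
$\mathcal KA$. These cosets form a $\Res_{k/\F_p}\GL_n$-torsor over a projective
scheme of lattices, and \eqref{eq:main} is a closed condition. It remains to
divide by constant changes of basis.
\end{proof}

\subsection{The Galois action}
For $g\in G_K$ put $\epsilon_g=g(u)/u\in\Z_p(1)\subset\cO^\flat$. Let $\Exp$ be
the exponential series truncated to degrees less than $p$, and let $\ell_g$ be
the similarly truncated logarithm of $\epsilon_g$. The map $g\mapsto\epsilon_g$
is onto modulo $p$th powers. We have $v(\ell_g)\ge ep/(p-1)$, with equality when
$\epsilon_g$ generates $\Z_p(1)$. The usual identities for exponentials and
logarithms hold modulo the ideal $\mathfrak a$ of elements of valuation at least
$ep^2/(p-1)$.

\begin{lem}\label{lem:ell}
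$\ell_g\equiv c\,(\ell_g/u^e)^p\pmod{u^p}$.
\end{lem}
\begin{proof}
Let $r:A_\cris\to A_\cris/(p,\mathrm{Fil}^p)=\cO^\flat/u^{ep}$ be the reduction
map. It takes $\varphi$ to the $p$th power map, and $t_g=\log[\epsilon_g]$ to
$\ell_g$. We can write $t_g=P(u)t'$ in $A_\cris$. As $\varphi(t_g)=pt_g$, we get
$t_g=(\varphi(P)/p)\varphi(t')$. Now apply $r$, using
$r(\varphi(P)/p)\equiv c\pmod{u^p}$ and
$r(t')\equiv\ell_g/u^e\pmod{u^{e(p-1)}}$.
\end{proof}

\begin{prop}\label{prop:G}
Let $A$ be the matrix of a Kisin module over $R$, and let
$\Theta\in M_n(k\otimes R)$. Then \eqref{eq:main} holds if and only if for every
$g\in G_K$ there is $G_g\in M_n(\cO^\flat_R)$ with
\begin{equation}\label{eq:G}
A\varphi(G_g)=G_g\,g(A),\qquad\varphi(G_g)\equiv\Exp(\ell_g\Theta)\pmod{u^p}.
\end{equation}
In that case $G_g$ is unique, and $g(\beta)=\beta G_g$ defines a continuous
semilinear action of $G_K$, commuting with $\varphi$, for which $G_{K_\infty}$
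fixes $\gM$.
\end{prop}
\begin{proof}
Let $D_i=A(\partial+\Theta)^i(A^{-1})$ be the matrix of $\nabla^i$ in the basis
$\beta$. It has a pole of order at most $h$. Since
$g(u^j)\equiv\Exp(j\ell_g)u^j$ modulo $u^j\mathfrak a$, we have
\begin{equation}\label{eq:Gamma}
\Gamma_g:=A\Exp(\ell_g\Theta)\,g(A)^{-1}\equiv
\sum_{i<p}\frac{\ell_g^i}{i!}D_i\pmod u.
\end{equation}
The congruence in \eqref{eq:G} defines a single class of matrices $G$ modulo
$u$. On that class $A\varphi(G)g(A)^{-1}\equiv\Gamma_g\pmod u$.

Suppose that \eqref{eq:main} holds. From $D_1=u^{-e}\Psi$ and
$D_{i+1}=\partial D_i+D_1D_i$ we get $u^{ei}D_i\equiv\Psi(0)^i\pmod u$. So
$\Gamma_g\equiv\Exp((\ell_g/u^e)\Psi(0))\pmod u$. By Lemma~\ref{lem:ell} and
\eqref{eq:main}, this gives
$\varphi(\Gamma_g)\equiv\Exp(\ell_g\Theta)\pmod{u^p}$. Hence
$G\mapsto A\varphi(G)g(A)^{-1}$ preserves the class. It is a contraction there,
uniformly in $g$, so it has a unique fixed point $G_g$, which is continuous in
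$g$. The matrix $G_g\,g(G_{g'})$ satisfies \eqref{eq:G} for $gg'$, because
$\ell_{gg'}\equiv\ell_g+g(\ell_{g'})$ modulo $\mathfrak a$. The identity matrix
satisfies \eqref{eq:G} for $g\in G_{K_\infty}$. Uniqueness now gives the
remaining assertions.

Conversely, suppose that the $G_g$ exist. Then
$\Gamma_g\equiv\varphi^{-1}(\Exp(\ell_g\Theta))\pmod u$. Fix $\ell=\ell_{g_1}$ of
valuation $ep/(p-1)$. For each $j\in\F_p$ there is a $g$ with
$\ell_g\equiv j\ell$ modulo $\mathfrak a$, so \eqref{eq:Gamma} gives
\[
\sum_{i<p}\frac{j^i\ell^i}{i!}D_i\equiv\Exp\bigl(j\varphi^{-1}(\ell\Theta)\bigr)
\pmod u\qquad(j\in\F_p).
\]
Both sides are polynomials in $j$ of degree less than $p$, so their linear terms
are congruent. By Lemma~\ref{lem:ell} this says that
\[
(\ell/u^e)\bigl(\Psi-\varphi^{-1}(c\Theta)\bigr)\equiv0\pmod u.
\]
As $v(\ell/u^e)=e/(p-1)<1$, the Laurent series $\Psi-\varphi^{-1}(c\Theta)$ has
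positive valuation. This is \eqref{eq:main}.
\end{proof}

By uniqueness, the action is independent of $\beta$ and compatible with base
change. By \S\ref{ss:EG}(2) we obtain a morphism $T:\cB_n\to\cX_n$. For $R$
finite, $T(M)$ is the representation
$(\gM\otimes_{k[[u]]}C^\flat)^{\varphi=1}$, and its restriction to
$G_{K_\infty}$ corresponds to the \'etale $\varphi$-module $\gM[1/u]$. Call a
finite $\F_p[G_K]$-module \emph{Breuil} if it is isomorphic to $T(M)$ for a
Breuil module $M$ over $\F_p$.

\begin{prop}\label{prop:ff}
\begin{enumerate}
\item For $R$ finite, $T$ is fully faithful on Breuil modules over $R$.
\item Breuil representations, and those of margin $a$, are closed under direct
sums and subquotients. The functor $T(M)\mapsto\gM$ is exact.
\item Let $R$ be a finite local $\F_p$-algebra and $V$ a representation on a
free $R$-module of rank $n$. If $V$ is Breuil as an $\F_p$-representation, then
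$V\cong T(M)$ for a Breuil module $M$ of rank $n$ over $R$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma~\ref{lem:contract}(2), the $G_{K_\infty}$-equivariant maps
$T(M)\to T(M')$ are the morphisms $b$ of Kisin modules. The matrix
$y=bG_g-G'_g\,g(b)$ satisfies $y\,g(A)=A'\varphi(y)$. So by
Lemma~\ref{lem:contract}(1) it vanishes if and only if
$\varphi(y)\equiv0\pmod{u^p}$. With $b_0=\varphi(b(0))$, this condition reads
\[
b_0\Exp(\ell_g\Theta)\equiv\Exp(\ell_g\Theta')b_0\pmod{u^p}.
\]
Since $ep/(p-1)<p$, it holds for all $g$ if and only if $b_0\Theta=\Theta'b_0$.

(2) Direct sums are clear. A subrepresentation gives a $\varphi$-submodule of
$\gM[1/u]$. In a basis of $\gM$ adapted to it, $A$ and the $G_g$ are block
triangular. By \eqref{eq:G}, so is $\Theta$. The diagonal blocks are Breuil
modules with the same margin, and they give the subrepresentation and the
quotient.

(3) Write $V=T(M)$ over $\F_p$. By (1), $R$ acts on $M$. For a finite $R$-module
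$F$, part (2) shows that $V\otimes_RF$ is Breuil with Kisin module
$\gM\otimes_RF$. So $F\mapsto\gM\otimes_RF$ is exact and takes $u$-torsion free
values. Hence $\gM/u\gM$ is flat over $R$, and $\gM$ is projective over
$\gS_R$. Its rank is constant because $\varphi$ permutes the factors of
$k\otimes R$ transitively, and it is $n$ by counting lengths.
\end{proof}

\subsection{Semistable representations}
We use the following results of Kisin \cite{Ki06} and Liu \cite{Li08,Li10}. Let
$\Lambda$ be a $G_K$-stable $\Z_p$-lattice in a semistable representation with
Hodge--Tate weights in $[r_0,r_1]\subset[0,p-2]$. There is a finite free
$\varphi$-module $\widetilde\gM$ over $W(k)[[u]]$, fixed by $G_{K_\infty}$, with
\[
\widetilde\gM\otimes W(C^\flat)=\Lambda\otimes W(C^\flat),\qquad
P^{r_1}\widetilde\gM\subset\varphi^*\widetilde\gM\subset P^{r_0}\widetilde\gM .
\]
The module $\varphi^*\widetilde\gM\otimes W(\cO^\flat)$ is $G_K$-stable. Let
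$S\subset A_\cris$ be the completed divided power envelope of $(P)$ in
$W(k)[u]$. Then $\varphi^*\widetilde\gM\otimes S$ carries a derivation
$\widetilde\nabla$ over $\partial$ (the negative of the monodromy operator) with
$\widetilde\nabla\varphi=p\varphi\widetilde\nabla$, and
\[
g(x)=\sum_{i\ge0}\frac{t_g^i}{i!}\,\widetilde\nabla^i(x)
\quad\text{in }\varphi^*\widetilde\gM\otimes A_\cris,
\qquad x\in\varphi^*\widetilde\gM .
\]

\begin{prop}\label{prop:st}
If $a\le er_0$ and $er_1\le h-a$, then $\Lambda/p\Lambda$ is Breuil of margin
$a$.
\end{prop}
\begin{proof}
Let $\widetilde A$ be the matrix of $\varphi$ in a basis of $\widetilde\gM$, and
let $\widetilde\Theta\in M_n(S)$ be the matrix of $\widetilde\nabla$ in the
induced basis of $\varphi^*\widetilde\gM$. The relation with $\varphi$ gives
\[
\widetilde\Theta=\bigl(p\,\varphi(\widetilde A\widetilde\Theta)
-\partial\varphi(\widetilde A)\bigr)\varphi(\widetilde A)^{-1},
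\]
which is a power series in $u^p$. Let $\Theta$ be its constant term modulo $p$.
The map $r$ in the proof of Lemma~\ref{lem:ell} takes the matrix of
$\widetilde\nabla^i$ to $\Theta^i$ modulo $u^p$, and it kills $t_g^i/i!$ for
$i\ge p$. So the matrices of $G_K$ on $\widetilde\gM\otimes\cO^\flat$ satisfy
\eqref{eq:G}. By Proposition~\ref{prop:G}, $(\widetilde\gM/p,\Theta)$ is a Breuil
module giving $\Lambda/p\Lambda$. The margin follows from $P\equiv u^e\pmod p$.
\end{proof}

For $\Lambda=\Z_p(-1)$ one has $\widetilde A=pP(u)/P(0)$. So $\omega^{-1}$
corresponds to $(\alpha u^e,0)$, where $\alpha=\varphi^{-1}(c)^{-1}$. If
$M=(A,\Theta)$ and $u^{h-e}A^{-1}$ has no pole, then
$M(-1):=(\alpha u^eA,\Theta)$ is a Breuil module. The uniqueness in
Proposition~\ref{prop:G} shows that $T(M(-1))=T(M)\otimes\omega^{-1}$.

\section{Extensions of Breuil modules}\label{sec:ext}

\subsection{Stable lattices}
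The lattice $\gM$ is stable under $u^e\nabla$, but usually not under $\nabla$.
The size of this failure controls the extensions.

\begin{df}
Let $0\le\delta\le N$. A Breuil module over $\F_p$, or its representation, has
\emph{class} $(\delta,N)$ if there is a $\nabla$-stable lattice $\gN$ with
\[
u^\delta\gN\subset\gM\subset\gN,\qquad
u^{-N}\gM_0\subset\gN\subset u^{N-\delta-h}\gM_0 .
\]
\end{df}

This property passes to direct sums. It passes to quotients by taking the image
of $\gN$, since morphisms commute with $\nabla$ on $\gM_0$ modulo $u^p$.

\begin{lem}\label{lem:fuchs}
Let $M$ be a free Breuil module of rank $n$ over a reduced ring. Then
$\nabla^i\gM\subset u^{-e(n-1)}\gM$ for all $i\ge0$.
\end{lem}
\begin{proof}
We may work over an algebraically closed field, and with one factor of
$\gS_R$. Let $0\ne x\in\gM$, and let $\nabla^dx=\sum_{i<d}a_i\nabla^ix$ be the
first linear relation over the field of Laurent series, so that $d\le n$. It is
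enough to show that the $a_i$ have no pole. Indeed, every $\nabla^ix$ is then an
integral combination of $x,\dots,\nabla^{d-1}x$, and these lie in
$u^{-e(n-1)}\gM$.

Suppose instead that $s=\max_i\bigl(-v(a_i)/(d-i)\bigr)$ is positive. Put on the
span of the $\nabla^ix$ the valuation for which $x,\dots,\nabla^{d-1}x$ are
orthogonal and $\nabla^ix$ has valuation $-si$. Then $\nabla$ lowers valuations
by at most $s$. Since $\partial$ does not lower valuations, $\nabla$ acts on
leading terms linearly, by a companion matrix. This matrix is not nilpotent, by
the choice of $s$, and $x$ is a cyclic vector for it. So $\nabla^ix$ has
valuation $-si$ for every $i$. This is impossible, as all $\nabla^ix$ lie in
$u^{-h}\gM_0$.
\end{proof}

\subsection{The extension theorem}

\begin{thm}\label{thm:ext}
Let $V_1$, $V_2$ be Breuil representations of classes $(\delta_1,N)$,
$(\delta_2,N)$, and suppose that $\delta:=\delta_1+\delta_2+e\le N$. Then every
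extension $0\to V_1\to V\to V_2\to0$ of $\F_p[G_K]$-modules is Breuil of class
$(\delta,N)$.
\end{thm}
\begin{proof}
We construct a space of extensions of Breuil modules, and show by counting
dimensions that it accounts for all Galois extensions.

Write $V_i=T(M_i)$, with $M_i=(A_i,\Theta_i)$ of rank $n_i$ and with stable
lattice $\gN_i$. Let $H$ be the space of $n_1\times n_2$ matrices over $k$. Using
the bases of the lattices $\gM_{i,0}$, identify $H((u))$ with
$\Hom(\gM_2[1/u],\gM_1[1/u])$. On it $\nabla x=\partial x+\Theta_1x-x\Theta_2$.
Consider the lattices
\[
L=\Hom(\gM_2,\gM_1),\qquad L^+=\Hom(\gN_2,u^{-\delta_2-e}\gN_1),\qquad
W=u^{-h}H[[u]].
\]
Then $L$ is stable under $u^e\nabla$, and $L^+$ is stable under $\nabla$. The
definition of class gives
\[
u^{-e}L\subset L^+\subset u^{2N-\delta-h}H[[u]]\subset W .
\]
Explicitly $L=A_1^{-1}H[[u]]A_2$, so $u^pH[[u]]\subset uL$. Define an
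$\F_p$-linear isomorphism $\gamma:L/uL\to H$ by
$\gamma(y)=c^{-1}\varphi\bigl((A_1yA_2^{-1})(0)\bigr)$.

\emph{Step 1: constructing extensions.} For $(x,\theta)\in W\times H$ put
\[
U_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
A=\begin{pmatrix}A_1&0\\0&A_2\end{pmatrix}U_x,\qquad
\Theta=\begin{pmatrix}\Theta_1&\theta\\0&\Theta_2\end{pmatrix}.
\]
The upper right block of $\Psi$ is $u^eA_1(\theta-\nabla x)A_2^{-1}$. So
\eqref{eq:main} is equivalent to
\begin{equation}\label{eq:cocycle}
u^e(\theta-\nabla x)\in L,\qquad\gamma\bigl(u^e(\theta-\nabla x)\bigr)=\theta .
\end{equation}
Let $Z\subset W\times H$ be the $\F_p$-vector space of solutions. We claim that
each of them is a Breuil module of class $(\delta,N)$.

As the $\Theta_i$ are nilpotent, the eigenvalues of $\nabla$ on $W/H[[u]]$ are
$-1,\dots,-h$. So $\nabla$ is invertible there, and it preserves the image of
$L^+$. By \eqref{eq:cocycle}, $\nabla x\in L^++H[[u]]$. Therefore
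$x\in x_0+L^+$ for some $x_0\in H[[u]]$.

We have $\gM_0=\gM_{1,0}\oplus\gM_{2,0}$ and
$\gM=U_x^{-1}(\gM_1\oplus\gM_2)$. Put
\[
\gN=U_x^{-1}(u^{-\delta_2-e}\gN_1\oplus\gN_2)
=U_{x_0}^{-1}(u^{-\delta_2-e}\gN_1\oplus\gN_2).
\]
This lattice is $\nabla$-stable, because $\theta-\nabla x\in L^+$. The first
expression gives $u^\delta\gN\subset\gM\subset\gN$. Since $U_{x_0}$ preserves
$\gM_0$, the second gives $u^{-N}\gM_0\subset\gN\subset u^{N-\delta-h}\gM_0$. As
$\delta\le N$, it follows that $\gM_0\subset\gM\subset u^{-h}\gM_0$. This proves
the claim.

We obtain a map $\Phi:Z\to\Ext^1_{G_K}(V_2,V_1)$. It is linear, because by
uniqueness the upper right block of $G_g$ is linear in $(x,\theta)$. It remains
to show that $\Phi$ is onto. All dimensions below are over $\F_p$. Tate's
duality and Euler characteristic formula give
\begin{equation}\label{eq:tate}
\dim\Ext^1_{G_K}(V_2,V_1)=e\dim H+h^0+h^2,
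\end{equation}
where $h^0=\dim\Hom_{G_K}(V_2,V_1)$ and
$h^2=\dim\Hom_{G_K}(V_1\otimes\omega^{-1},V_2)$.

\emph{Step 2: counting solutions.} The space $Z$ contains $uL\times0$, and the
quotient $\overline Z$ is the kernel of
\[
d:W/uL\oplus H\longrightarrow u^eW/uL,\qquad
(x,\theta)\longmapsto u^e(\theta-\nabla x)-\gamma^{-1}(\theta).
\]
Hence $\dim\overline Z=(e+1)\dim H+\dim\operatorname{coker}d$. We show that
$\dim\operatorname{coker}d\ge h^2$.

Since $N-\delta_1\ge e$, the Breuil module $M_1(-1)$ is defined. By
Proposition~\ref{prop:ff}(1), the morphisms $b:M_1(-1)\to M_2$ form a space of
dimension $h^2$. Given such a $b$, put $z=\varphi(b(0))$. Then
\[
z\Theta_1=\Theta_2z,\qquad u^{-e}A_2zA_1^{-1}\equiv\alpha\,b(0)\pmod u .
\]
For $y\in u^eW$, let $\xi_b(y)$ be the trace from $k$ to $\F_p$ of the constant
term of $\tr(u^{-e}zy)$. The first relation shows that $\xi_b(u^e\nabla x)=0$
for all $x$. The second shows that, for $y\in L$,
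\[
\xi_b(y)=\mathrm{Tr}_{k/\F_p}\tr\bigl(\alpha\,b(0)\varphi^{-1}(c\gamma(y))\bigr)
=\mathrm{Tr}_{k/\F_p}\tr\bigl(z\gamma(y)\bigr)=\xi_b\bigl(u^e\gamma(y)\bigr).
\]
So $\xi_b$ vanishes on $uL$ and on the image of $d$. If $\xi_b$ vanishes on
$u^eH$, then $z=0$, and so $b=0$ by Lemma~\ref{lem:contract}(1). Therefore
\[
\dim\overline Z\ge(e+1)\dim H+h^2 .
\]

\emph{Step 3: counting split solutions.} If $\Phi(x,\theta)=0$, then the
extension of Breuil modules splits, by Proposition~\ref{prop:ff}(1). Writing out
a splitting, we find $b\in H[[u]]$ such that, with $b_0=\varphi(b(0))$,
\[
(x,\theta)=\bigl(A_1^{-1}bA_2-\varphi(b),\ b_0\Theta_2-\Theta_1b_0\bigr).
\]
Modulo $uL\times0$, the right hand side is a linear function of $b(0)\in H$. It
vanishes when $b$ is a morphism $M_2\to M_1$, and such a morphism is determined
by $b(0)$. So the image of $\ker\Phi$ in $\overline Z$ has dimension at most
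$\dim H-h^0$. Consequently
\[
\dim\Phi(Z)\ge\dim\overline Z-(\dim H-h^0)\ge e\dim H+h^0+h^2 .
\]
By \eqref{eq:tate}, $\Phi$ is onto.
\end{proof}

The theorem involves no bound on dimensions, as the following case illustrates.

\begin{cor}
Let $V$ be a finite $\F_p[G_K]$-module with a filtration of length $l$ whose
graded pieces are unramified. If $2e(l-1)\le p-2$, then
$V\otimes\omega^{1-l}$ is Breuil.
\end{cor}
\begin{proof}
Put $N=e(l-1)$. The graded pieces of the twist come from pairs $(u^Ng,0)$ with
$g$ constant. These have class $(0,N)$. Apply Theorem~\ref{thm:ext} $l-1$ times.
\end{proof}

\section{The local structure of the Emerton--Gee stack}\label{sec:main}

In this section $n\ge2$ and $p>en+1$.

\subsection{Semistable lifts of small weight}
For $s\in\Z_{(p)}/\Z$, let $\chi_s:I_K\to\bar k^\times$ be the character
$g\mapsto g(\pi^s)/\pi^s$. For an embedding $\sigma:k\to\overline\F_p$, choose an
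extension $\tilde\sigma$ to $\bar k$. Let
$S_\sigma(\rbar)\subset\mathbb R/\Z$ be the set of $s$ such that
$\tilde\sigma\chi_s$ is a constituent of $\rbar|_{I_K}$. It has at most $n$
elements. It is independent of $\tilde\sigma$, because the constituents are
permuted by the $q$th power map. We write $\|s\|$ for the distance from $s$ to
$\Z$.

A character $\eta:k^\times\to\overline\F_p^\times$ can be written as
$\prod_\sigma\sigma^{d_\sigma}$ with digits $0\le d_\sigma\le p-1$. We also
regard it as a character of $\Gal(K(\pi^{1/(q-1)})/K)=k^\times$. Then
$S_\sigma(\eta)$ consists of the single number
$s_\sigma(\eta)=\sum_{i=0}^{[k:\F_p]-1}d_{\sigma\varphi^i}\,p^i/(q-1)$, and
\begin{equation}\label{eq:digit}
d_{\sigma\varphi^{-1}}\le p\,s_\sigma(\eta)\le d_{\sigma\varphi^{-1}}+1 .
\end{equation}
For a tuple $\underline\eta=(\eta_1,\dots,\eta_n)$, let $\tau(\underline\eta)$ be
the inertial type given by the sum of the Teichm\"uller lifts of the $\eta_i$.
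The next lemma is a form of the usual bound on tame inertia weights.

\begin{lem}\label{lem:close}
If $\rbar$ is a point of $\cX_n^{0,\tau(\underline\eta)}$, then each
$s_\sigma(\eta_i)$ is within distance $en/p$ of $S_\sigma(\rbar)$.
\end{lem}
\begin{proof}
A lift of this type becomes semistable over $K(\pi^{1/(q-1)})$, with weights in
$[0,n-1]$. Put $w=u^{1/(q-1)}$. The Kisin module of the lift, reduced modulo
$\varpi$, is a free $(k\otimes\F)[[w]]$-module inside
$\rbar\otimes_{\F_p}C^\flat$, for which $u^{e(n-1)}$ kills the cokernel of
$\varphi$. It is stable under $G_{K_\infty}$, which acts through $k^\times$. On
each $\sigma$-component of its reduction modulo $w$, this action is
$\bigoplus_i\eta_i$ (see \cite[\S4.6]{EG23}).

Fix $i$ and $\sigma$. Passing to a suitable irreducible subquotient $V$ of
$\rbar$, we get such a module $\gM\subset V\otimes_{\F_p}C^\flat$ and an
$\eta_i$-eigenvector $x\notin w\gM$ in its $\sigma$-component. Let $C$ be the
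matrix expressing a $k[[w]]$-basis of $\gM$ in terms of an $\F_p$-basis of $V$.
Then $\varphi(C)=CA$, whence $v(C)\ge0$ and $v(C^{-1})\ge-e(n-1)/(p-1)$. So the
least valuation $s$ of a coordinate of $x$ satisfies
\[
0\le s\le e(n-1)/(p-1)\le en/p .
\]
Wild inertia in $G_{K_\infty}$ acts trivially on $V$ and on $x$. So the
coordinates of $x$ are tame over $k((u))$, and $s\in\Z_{(p)}$. The leading
coefficient of $x$ is then a non-zero vector in $V\otimes_{\F_p}\bar k$ showing
that $\eta_i\cdot(\tilde\sigma\chi_s)^{-1}$ occurs in $V|_{I_K}$ for some
$\tilde\sigma$. Thus $s_\sigma(\eta_i)-s\in S_\sigma(\rbar)$.
\end{proof}

\begin{df}
For an integer $a\ge0$, let $\cU_a\subset\cX_n$ be the complement of the
finitely many closed substacks $\cX_n^{0,\tau(\underline\eta)}$ for which
$\|s_\sigma(\eta_i)\|<(a+en+1)/p$ for some $i$ and $\sigma$.
\end{df}

\begin{prop}\label{prop:U}
\begin{enumerate}
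\item Every $\overline\F_p$-point of $\cU_a$ has a semistable lift with regular
Hodge--Tate weights in $[a/e,(h-a)/e]$.
\item $\cU_a$ contains every $\rbar$ such that $\|s\|\ge(a+2en+1)/p$ for all
$\sigma$ and all $s\in S_\sigma(\rbar)$.
\item If $p\ge2n(a+2en+2)$, then the twists of $\cU_a$ by the characters of
$k^\times$ cover $\cX_n$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\underline\eta$ be attached to $\rbar$ by Proposition~\ref{prop:global}.
By part (1) of that proposition and the definition of $\cU_a$, all
$\|s_\sigma(\eta_i)\|$ are at least $(a+en+1)/p$. By \eqref{eq:digit}, the digits
$d_{\sigma,i}$ of $\eta_i$ satisfy
\[
a+en\le d_{\sigma,i}\le p-a-en-1 .
\]
Write $d_{\sigma,i}=\sum_\kappa b_{\kappa,i}$, where $\kappa$ runs over the $e$
embeddings of $K$ above $\sigma$, and each $b_{\kappa,i}$ is
$\lfloor d_{\sigma,i}/e\rfloor$ or $\lceil d_{\sigma,i}/e\rceil$. Let
$\lambda_\kappa$ be the dominant rearrangement of $(b_{\kappa,i})_i$. Then
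$\underline\eta$ is the reduction of an extremal weight of $L_\lambda$. So
$\rbar$ has a semistable lift of Hodge type $\lambda$, by
Proposition~\ref{prop:global}(2). Its weights are in the required interval,
since $eb_{\kappa,i}\ge a$ and
$e(b_{\kappa,i}+n-1)\le d_{\sigma,i}+en-1\le h-a$.

(2) This follows from Lemma~\ref{lem:close}.

(3) For each $\sigma$, the set $S_\sigma(\rbar)$ misses an open arc of length
$1/n$. Let $y_\sigma$ be its midpoint. By \eqref{eq:digit} we can choose the
digits of $\eta$ so that $\|y_\sigma+s_\sigma(\eta)\|\le1/p$ for all $\sigma$.
Then every $s\in S_\sigma(\rbar\otimes\eta)$ has $\|s\|\ge1/(2n)-1/p$, and (2)
applies.
\end{proof}

Theorem~\ref{thm:lifts} is the case $a=0$ of parts (1) and (3).

\subsection{The proof of Theorem~\ref{thm:main}}
Put $a=e(mn-1)$ and $\cU=\cU_a$. We have
\[
2n(a+2en+2)=(2m+4)en^2+2n(2-e)\le(2m+5)en^2\le p,
\]
so part (2) of the theorem is Proposition~\ref{prop:U}(3). We prove part (1) in
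three steps.

\emph{Step 1: if $R$ is a finite local $\F$-algebra and $V\in\cU_\red(R)$, then
$V$ is Breuil of margin $a$.} By Proposition~\ref{prop:ff}(2) we may enlarge the
residue field of $R$, and so assume that it is the residue field of $\cO$. Let
$\rbar$ be the reduction of $V$. A basis of $V$ gives a map
$R^\square_{\rbar}/\varpi\to R$ killing $I_{\rbar}$.

By Proposition~\ref{prop:U}(1), $\cU_\red$ is covered by finitely many closed
substacks $\cX_n^{\lambda,1}$, whose Hodge--Tate weights lie in
$[a/e,(h-a)/e]$. Let $R'$ be the reduced $\cO$-flat quotient of
$R^\square_{\rbar}$ whose spectrum is the union of the corresponding
$\Spec R^{\st,\lambda,1}_{\rbar}$. Since $I_{\rbar}$ is radical,
$R^\square_{\rbar}\to R$ factors through $R'$.

The ring $R'[1/p]$ is reduced and Jacobson, so the kernels of the
$\overline\Q_p$-points of $R'$ have zero intersection. By compactness, finitely
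many of these kernels have intersection inside the open ideal $\ker(R'\to R)$.
The quotient of $R'$ by that finite intersection is an order in a product of
$p$-adic fields. The representation $\Lambda$ over this order is a lattice in a
semistable representation with weights in $[a/e,(h-a)/e]$, and $V$ is a quotient
of a sum of copies of $\Lambda/p\Lambda$. Now apply Propositions~\ref{prop:st}
and~\ref{prop:ff}(2).

\emph{Step 2: the reduced stacks.} By Step 1 and Proposition~\ref{prop:ff}, the
morphism $\cB_n\times_{\cX_n}\cU_\red\to\cU_\red$ is an equivalence on points
with values in finite local algebras. By Lemma~\ref{lem:iso} it is an
isomorphism. Its source is therefore a reduced closed substack of $T^{-1}(\cU)$
with the same underlying space, so it is $T^{-1}(\cU)_\red$. Taking powers of
ideals, we get
\[
\cB_n\times_{\cX_n}\cU^{(m)}=T^{-1}(\cU)^{(m)} .
\]

\emph{Step 3: the thickenings.} By Lemma~\ref{lem:iso} and
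Proposition~\ref{prop:ff}, it remains to show that every $V\in\cU^{(m)}(R)$, with
$R$ finite local, is Breuil. Let $J\subset R$ be the ideal defined by
$\cU_\red$, so that $J^m=0$. By Steps 1 and 2, $V/JV=T(M)$ for a Breuil module
$M$ over $R/J$ of margin $a$, and $M$ is a point of the reduced stack
$T^{-1}(\cU)_\red$. After a finite \'etale extension, $M$ is pulled back from a
reduced smooth chart. So Lemma~\ref{lem:fuchs} applies to it, and
$\gN=\sum_i\nabla^i\gM$ satisfies
\[
u^{e(n-1)}\gN\subset\gM\subset\gN,\qquad
u^{-a}\gM_0\subset\gN\subset u^{a-h}\gM_0 .
\]
Thus $V/JV$ has class $(e(n-1),a)$. Each $J^jV/J^{j+1}V$ is a quotient of a sum
of copies of $V/JV$, so it has the same class. By Theorem~\ref{thm:ext} and
induction, $V/J^jV$ is Breuil of class $(e(jn-1),a)$ for $1\le j\le m$. The
hypothesis of that theorem holds at each stage, because $e(jn-1)\le a$. Taking
$j=m$ completes the proof. \qed

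\subsection{The proof of Corollary~\ref{cor:cycles}}
Take $m=1$. Twisting by a Teichm\"uller character only changes inertial types, so
we may assume that $\rbar$ lies in $\cU$. By Proposition~\ref{prop:ff}(2), the
Breuil liftings of $\rbar$ to finite $\F$-algebras are pro-represented by a
quotient $R^\Br_{\rbar}$ of $R^\square_{\rbar}/\varpi$. By parts (1) and (3) of
the same proposition, its formal spectrum is the pullback of $\cB_n$ to
$R^\square_{\rbar}/\varpi$. So it is a versal ring of $\cB_n$. The completed
local ring of the smooth chart $Y_{n,\F}$ at a corresponding point is also
versal. This proves (1).

By Theorem~\ref{thm:main}, $\Spec R^\Br_{\rbar}$ has underlying set
$V(I_{\rbar})$. By \S\ref{ss:EG}(3), this set contains all the special fibres in
question. By Proposition~\ref{prop:U}(1), it is the union of finitely many of
them. They are all equidimensional of the same dimension, so (2) follows. The
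cycles $\mathcal C_a$ are by definition linear combinations of cycles of such
special fibres. \qed

\subsection{The proof of Corollary~\ref{cor:unram}}
Take $\pi=-p$, so that $c=1$, and put $\nu=(p-1)/2$. The pairs $(u^\nu g,0)$ with
$g$ constant give exactly the twists by $\omega^\nu$ of the unramified
representations. These have $S_\sigma=\{1/2\}$, so they lie in $\cU_{n-1}$ by
Proposition~\ref{prop:U}(2). By Theorem~\ref{thm:main} with $m=1$, it is enough
to describe $Y_{n,\red}$ near these points.

Consider the open subscheme of $Y_n$ given by the big cell of the loop group. On
it the coset of $A$ has a unique representative
\[
A=u^\nu gQ,\qquad g\in\GL_n(R),\qquad
Q=1+Q_1u^{-1}+Q_2u^{-2}+\cdots\in\GL_n(R[u^{-1}]).
\]
The matrix $(Q\Theta-\partial Q)Q^{-1}$ is a polynomial in $u^{-1}$ with constant
term $\Theta$. So \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:Q}
Q\Theta-\partial Q=(\Theta+u^{-1}g^{-1}\Theta g)\,Q,
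\end{equation}
that is, to $(i-\ad\Theta)Q_i=g^{-1}\Theta g\,Q_{i-1}$ for all $i\ge1$.

Take a point of this subscheme over a field. Then $\Theta^n=0$. The lattice
$\gN=\sum_i\nabla^i\gM$ lies between $\gM_0$ and $u^{-h}\gM_0$. The generalised
eigenspaces of $\nabla$ on $u^{-h}\gM_0/\gM_0$ are its homogeneous pieces, so
$\gN$ is homogeneous. As $\gN$ contains $\gM=u^{-\nu}Q^{-1}\gM_0$, it contains
$u^{-\nu}\gM_0$. Lemma~\ref{lem:fuchs} now gives $Q\gM_0\subset u^{1-n}\gM_0$.
Thus $Q_i=0$ for $i\ge n$, the pair $(g,\Theta)$ lies in $Z_n$, and it determines
$Q$.

Conversely, let $(g,\Theta)$ be a point of $Z_n$ over a reduced $\F$-algebra. Then
$Q=\sum_{i<n}Q_iu^{-i}$ solves \eqref{eq:Q}. Since $\tr\Theta=0$, it follows that
$\partial\det Q=0$. The degree of $\det Q$ in $u^{-1}$ is less than $p$, so
$\det Q=1$. The matrices $Q$ and $Q^{-1}$ have poles of order at most
$(n-1)^2\le h-\nu$. Hence $(u^\nu gQ,\Theta)$ is a point of $Y_n$. The two
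constructions are mutually inverse on the reduced schemes, and are compatible
with conjugation. \qed

\appendix
\section{Change of weight at Iwahori level}

We regard a tuple $\underline\eta$ of characters of $k^\times$ as a character of
the diagonal torus of $\GL_n(k)$, and so of the Iwahori subgroup of
$\GL_n(\cO_K)$.

\begin{aprop}\label{prop:global}
Let $p>en+1$, and let $\rbar:G_K\to\GL_n(\overline\F_p)$ be continuous. There is
a tuple $\underline\eta$ with the following properties.
\begin{enumerate}
\item $\rbar$ has a potentially semistable lift of Hodge type $0$ whose inertial
type is $\tau(\underline\eta)$ or its dual.
\item $\rbar$ has a semistable lift of Hodge type $\lambda$ whenever
$\underline\eta$ is a Jordan--H\"older factor of the restriction of
$L_\lambda\otimes_\cO\F$ to the Iwahori subgroup.
\end{enumerate}
\end{aprop}

The alternative in (1) depends only on normalisations, and does not affect the
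distances $\|s_\sigma(\eta_i)\|$.

\begin{proof}
By \cite[Thm.~6.4.4]{EG23}, $\rbar$ has a potentially diagonalisable lift with
regular weights. As $p\nmid2n$, it therefore has a suitable globalisation in the
sense of \cite[\S5.1, Cor.~A.7]{EG14}. This provides a CM extension $F/F^+$, a
definite unitary group over $F^+$ which is $\GL_n(K)$ at every place above $p$,
and a maximal ideal $\mathfrak m$ of the Hecke algebra. The Galois representation
attached to $\mathfrak m$ is irreducible, and restricts to $\rbar$ at a chosen
place of $F$ over each $v\mid p$. The space $S(U,W)_{\mathfrak m}$ of algebraic
modular forms of \cite[\S5.2]{EG14} is non-zero for some level $U$ and some
$\cO$-free coefficient module $W$.

Shrink $U$ so that it is the Iwahori subgroup at each $v\mid p$. Since
$[F(\zeta_p):F]\ge(p-1)/e>n$, the unitary group has no rational element of order
$p$. So $W\mapsto S(U,W)_{\mathfrak m}$ is exact. It follows that
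$S(U,\bigotimes_v\underline\eta_v)_{\mathfrak m}\ne0$ for some mod $p$
characters $\underline\eta_v$ of the Iwahori subgroups. It also follows that
$S(U,W)_{\mathfrak m}$ is non-zero and $\cO$-free for every lattice $W$ whose
reduction has $\bigotimes_v\underline\eta_v$ as a Jordan--H\"older factor.

Fix $v_0\mid p$ and put $\underline\eta=\underline\eta_{v_0}$. Take
$W=\bigotimes_vW_v$, where $W_v$ is the Teichm\"uller lift of $\underline\eta_v$
for $v\ne v_0$. For (1), let $W_{v_0}$ be the Teichm\"uller lift of
$\underline\eta$. For (2), let $W_{v_0}=L_\lambda$. In each case we get an
automorphic representation whose Galois representation lifts $\rbar$ at $v_0$,
with Hodge type $0$ or $\lambda$ respectively, as in \cite[\S5.3]{EG14}.

In the first case, the component at $v_0$ has a vector on which the Iwahori
subgroup acts by the inverse of the Teichm\"uller lift of $\underline\eta$. So it
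is a subquotient of a tame principal series with that inertial character. In the
second case it has an Iwahori-fixed vector, so it is a subquotient of an
unramified principal series. By local-global compatibility at $p$
\cite[Thm.~1.1]{BLGGT}, the lift is potentially semistable, with inertial type
as in (1) in the first case and trivial inertial type in the second.
\end{proof}

\end{document}
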